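\documentclass[12pt]{amsbook}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\Om{\Omega}
\def\Sg{\Sigma}
\def\de{\delta}
\def\ep{\epsilon}
\def\om{\omega}
\def\we{\wedge}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cG{\mathcal{G}}
\def\cM{\mathcal{M}}
\def\cU{\mathcal{U}}
\def\cZ{\mathcal{Z}}
\DeclareMathOperator*{\avg}{avg}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\frontmatter
\title{Quasisymmetric Embeddings of Homology Spheres in Four-Space.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents
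\mainmatter

\chapter*{Introduction.}

We show that the Poincar\'e homology sphere has no bi-Lipschitz embedding in
$\R^4$, and not even a quasisymmetric one, although it has a topological
embedding. We begin with what is known about such embeddings, and then state
the result and outline its proof.

An embedding $f$ of a metric space in $\R^n$ is \emph{quasisymmetric} if there
is a homeomorphism $\eta$ of $[0,\infty)$ such that
$|f(a)-f(x)|\le\eta(s)|f(b)-f(x)|$ whenever $\dist(a,x)\le s\dist(b,x)$. This
class contains the bi-Lipschitz embeddings, and also the embeddings which are
bi-Lipschitz for a snowflaked metric $\dist^{\gamma}$, $0<\gamma<1$. The problem
of replacing a topological embedding by one of these was studied by Luukkainen
and Tukia \cite{LT}, and in codimension one by Luukkainen \cite{L}. If $n\neq4$,
a closed smooth $(n-1)$--manifold which embeds topologically in $\R^n$ also has a
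bi-Lipschitz embedding. This is classical for $n\le3$. For $n\ge5$, one makes the
embedding locally flat by the theorem of Ancel and Cannon \cite{AC} and applies
Sullivan's approximation theorem \cite{S}, \cite[theorem 4.4]{TV2} to a bicollar.

In dimension four, Freedman \cite{F} proved that every homology $3$--sphere
embeds topologically. The Poincar\'e sphere does not embed smoothly, by Rokhlin's
theorem. The closest earlier work to ours is that of Donaldson and Sullivan
\cite{DS}, who extended Donaldson's theory \cite{D} to quasiconformal
$4$--manifolds. Their method excludes embeddings of the Poincar\'e sphere which
can be flattened locally by quasiconformal charts. However, a bi-Lipschitz
hypersurface can be wild (see \cite{M}), and then it bounds no manifold to which
their theory could be applied. As far as we know, it has remained open whether
the statement of the previous paragraph holds for $n=4$. It does not.

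\begin{mainthm}
Let $Y$ be an integral homology $3$--sphere with a Riemannian metric. Suppose
that $Y$ bounds a compact, connected, smooth, negative definite $4$--manifold $W$
with $H_1(W;\Z)=0$, and that some class $e\in H^2(W;\Z)$ of square $-2$ is not a
sum of two classes of square $-1$. Then $Y$ has no quasisymmetric embedding in
$\R^4$.
\end{mainthm}

A root in an $E_8$ summand of the intersection form satisfies the hypothesis. The
usual plumbing bounded by the Brieskorn sphere $\Sg(2,3,6n-1)$ has such a
summand, whence:

\begin{maincor}
The Poincar\'e sphere, and more generally each $\Sg(2,3,6n-1)$, $n\ge1$, embeds
topologically in $\R^4$ but has no quasisymmetric embedding in $\R^4$. In
particular, neither it nor any of its snowflakes has a bi-Lipschitz embedding in
$\R^4$.
\end{maincor}

For even $n$ these manifolds have Rokhlin invariant zero.

The proof glues $W$ to the domain $\Om$ enclosed by the embedded copy of $Y$ and
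studies anti-self-dual connections on the result, without using charts along the
seam. Chapter 1 gives $\Om$ and the interior of $W$ complete metrics of bounded
geometry, in their own conformal classes, and compares their ends by a map of
degree $\pm1$. Its main result is a Hardy inequality for connections, which uses
the other side of the hypersurface and needs no control of the local fundamental
groups of $\Om$.

Chapter 2 contains the linear theory. As in \cite{DS}, it rests on the fact that
the self-dual and anti-self-dual parts of an exact form have the same $L^2$ norm.
See also \cite[chapter 3]{G}, where this identity is combined with small weights
on a noncompact manifold. Here a small weight makes the gauge transformations
continuous across the seam.

Chapter 3 shows that a certain one-dimensional moduli space is compact. The main
point is that energy cannot be lost in the seam. The contradiction then comes
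from counting boundary points, as in the argument of Fintushel and Stern
\cite{FS}.

\chapter{Analysis near a quasisymmetric hypersurface.}

From now on $Y$, $W$ and $e$ are as in the theorem, and we suppose that
$f:Y\to\R^4$ is a quasisymmetric embedding. The first section fixes notation and
describes the complement of $f(Y)$. The second compares that complement with a
collar of $W$. The third proves two Hardy inequalities. Constants $C$ depend only
on these fixed data unless we say otherwise.

\section{Set-up.}

Give $W$ a smooth metric $g_0$ equal to $dt^2+g_Y$ on a collar $Y\times[0,1]$,
with $t=0$ on the boundary. Extend $t$ smoothly, with $t\ge1$ off the collar. On
the interior $W^\circ$ we use the metric $g=t^{-2}g_0$.

Let $\Sg=f(Y)$ and $d(x)=\dist(x,\Sg)$. Let $\Om$ and $\Om'$ be the bounded and
unbounded components of $\R^4\setminus\Sg$. By Alexander duality, $\Om$ and
$\Om'\cup\{\infty\}$ are acyclic, and $\bar\Om$ has the \v Cech cohomology of a
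point. Choose a regularized distance $\varrho$, smooth off $\Sg$, with
$d/2\le\varrho\le2d$ and $|\partial^j\varrho|\le C_jd^{1-j}$. On
$\R^4\setminus\Sg$ we use the metric $g=\varrho^{-2}|dx|^2$.

The metrics $g$ on $W^\circ$ and $\Om$ are complete and have bounded geometry.
The symbols $|\cdot|$ and $\nabla$, and the words ``unit ball'', refer to $g$.
The symbols $|\cdot|_0$ and $D$ refer to $g_0$ or to the Euclidean metric, and
$B(x,r)$ is a ball for one of those metrics. Self-duality, the $L^2$ norm of a
$2$--tensor and the $L^4$ norm of a $1$--form are conformally invariant.

For spheres, the following lemma is known \cite{V}, \cite{M}. We include the
compactness argument.

\begin{lemma}\label{L:unif}
Fix $R>0$. There is $c>0$ such that $\Om'\cap B(z,r)$ contains a ball of radius
$2cr$ for all $z\in\Sg$ and $r\le R$. For each $L$ there is $L'$ such that any
two points of $\Om'\cap B(z,r)$ with $d\ge r/L$ are joined by a path of length at
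most $L'r$ in $\Om'\cap\{d\ge r/L'\}$.
\end{lemma}
\begin{proof}
Since $\Om'$ is connected with boundary $\Sg$, a sequence of counterexamples has
$r_i\to0$. Rescale $\R^4$ by $1/r_i$ about $z_i$, and rescale $Y$ about
$f^{-1}(z_i)$ so that the image of its unit ball has diameter one. A subsequence
converges locally uniformly to a quasisymmetric embedding $f_\infty:\R^3\to\R^4$
\cite{TV1}. By quasisymmetry, distant points have distant images, uniformly in
$i$. Hence $f_\infty$ is proper and the rescaled copies of $\Sg$ converge locally
to its image.

That image separates $\R^4$ into two components and is the boundary of each. A
path from one component to the other has odd intersection number with $f_\infty$,
hence with the rescaled $f$ for large $i$. After passing to a subsequence,
compact subsets of one component eventually lie in $\Om'$, and compact subsets of
the other in $\Om$. A ball or a path in the first component now contradicts the
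choice of the sequence.
\end{proof}

In particular $\Sg$ has no point of density, so it has measure zero.

\section{Comparison with the collar.}

\begin{prop}\label{P:k}
After composing $f$ with a reflection if necessary, there are a neighborhood
$N=\{d<d_0\}$ of $\Sg$, a number $t_0>0$ and a continuous map
$k:N\to Y\times[0,\frac12)$ with the following properties. We write $t$ for
$t\circ k$.
\begin{enumerate}
\item $k^{-1}(Y\times0)=\Sg$, and $k=f^{-1}$ on $\Sg$. Off $\Sg$, the map $k$ is
smooth with bounded derivatives of all positive orders, and preimages of unit
balls have bounded volume.
\item If $|x'-x|\le Ld(x)$, then $t(x')\le C_L\,t(x)$.
\item The set $\{t\le t_0\}$ is compact in $N$. Over $Y\times(0,t_0)$, the degree
of $k$ is $-1$ on $\Om$ and $+1$ on $\Om'$.
\item For small $\ep$ there is a smooth map $k_\ep:N\to W^\circ$, equal to $k$
where $\varrho\ge2\ep$. It has the bounds in (1), uniformly in $\ep$, for the
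metric $\max(\varrho,\ep)^{-2}|dx|^2$. On $\{\varrho<3\ep\}$, the function
$t\circ k_\ep$ tends uniformly to $0$ with $\ep$.
\item Let $\rho(y,t)=\diam f(B(y,t))$. There is a smooth map
$\tilde f:Y\times(0,1)\to\R^4$ with $|\nabla^j\tilde f|\le C_j\rho$ for $j\ge1$,
and
\[ |\tilde f(k(x))-x|+\rho(k(x))\le Cd(x). \]
Moreover $\rho\in L^4(g)$.
\end{enumerate}
\end{prop}
\begin{proof}
For $z\in\Sg$ and small $s$, let $\tau(z,s)=\diam f^{-1}(\Sg\cap B(z,s))$. Since
$\Sg$ is connected, $\Sg\cap B(z,s)$ has diameter between $s$ and $2s$. The
distortion estimate for diameters of nested sets \cite{TV1} shows that each of
\begin{equation}\label{E:qs}
 |z-z'|+s'\le Ls,\qquad \dist(f^{-1}z,f^{-1}z')+\tau(z',s')\le L\,\tau(z,s)
\end{equation}
implies the other, with a new constant depending on $L$.

Consider the region $\{(x,s):d(x)<8s,\ s<s_0\}$ of hyperbolic $5$--space. Send
$(x,s)$ to $(f^{-1}z,\tau(z,s))$, where $z$ is a point of $\Sg$ nearest to $x$.
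By \eqref{E:qs}, two points are at bounded distance if and only if their images
in $W^\circ$ are. Embed $Y$ in a Euclidean space, average this map with a
partition of unity at a small fixed hyperbolic scale, and project back to $Y$.
The result is a smooth map $K$ at bounded distance from the first one, with
bounded derivatives.

Put $k(x)=K(x,\varrho(x))$ and $k_\ep(x)=K(x,\ep h(\varrho(x)/\ep))$. Here $h$ is
smooth and nondecreasing, $h(s)\ge s$, $h=1$ on $[0,\frac12]$ and $h(s)=s$ for
$s\ge2$. Then (1), (2) and (4) follow from \eqref{E:qs}.

For (3), change the sign of $t$ on $\Om$. The resulting map to $Y\times\R$ is
proper over a neighborhood of $Y\times0$, so the two degrees are opposite. A
regular level set of $t$ in $\Om'$ has winding number $1$ about $\Om\setminus N$
and $0$ about $\Om'\setminus N$. By Alexander duality it is homologous in $N$ to
$\pm f_*[Y]$. The $Y$--component of $k$ is a left inverse of $f$, so it has
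degree $\pm1$ on the level set. A reflection adjusts the sign.

For (5), mollify $f$ at scale $t$ and use \eqref{E:qs} again. By (3), $k$ maps
$\Om\cap N$ onto a set containing $Y\times(0,t_0)$. Its Jacobian is bounded, so
the integral of $\rho^4$ over that collar is at most
$C\int_\Om d^4\varrho^{-4}dx<\infty$.
\end{proof}

Let $N_0=\{t<t_0\}\subset N$. Redefine $t$ outside $N_0$ so that it is smooth,
bounded and at least $t_0$ on $\R^4\setminus N_0$. Fix a cut-off function
$\theta$ with compact support in $N$, equal to $1$ on $N_0$.

\section{Hardy inequalities.}

A \emph{weight} is a smooth nonincreasing function $w$ of $t>0$, equal to $1$ for
$t\ge t_0$, with $|tw'|\le w$. On $W^\circ$ and on $\Om$ we put
\[ \|\om\|_{l,w}^2=\sum_{j\le l}\int w^2|\nabla^j\om|^2\,d\mathrm{vol}_g . \]
We write $H^l_\de$ for the space obtained from a weight comparable to $t^{-\de}$.
The constants below do not depend on $w$. By proposition \ref{P:k}(1) and the
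Sobolev embedding on unit balls,
\begin{equation}\label{E:pull}
 \|\theta k^*\om\|_{l,w}\le C\|\om\|_{l+3,w}.
\end{equation}

Let $M\phi(x)$ be the supremum of the Euclidean averages $\avg_{B(x,r)}|\phi|$
over $r\le Ld(x)$, for some fixed large $L$. By proposition \ref{P:k}(2) we have
$wM\phi\le CM(w\phi)$. The maximal theorem therefore gives
\begin{equation}\label{E:max}
 \int_\Om w^2(M\phi)^2dx\le C\int_{\R^4}w^2\phi^2dx .
\end{equation}

The first inequality is the pointwise Hardy inequality of \cite{H}.

\begin{lemma}\label{L:hardy}
If $\xi\in W^{1,1}_{loc}(\R^4)$ vanishes on $\Om'$, then
$|\xi|\le Cd^2M(|d\xi|_0/d)$ almost everywhere on $\Om$. Hence
$\|\xi\|_{0,w}\le C\|d\xi\|_{0,w}$.
\end{lemma}
\begin{proof}
By lemma \ref{L:unif}, $\xi$ vanishes on a definite fraction of $B(x,2d(x))$. So
$|\xi(x)|$ is bounded by the Riesz potential of $|d\xi|_0$ over this ball, and
thus by $Cd(x)M(|d\xi|_0)(x)$. On the ball, $d\le3d(x)$. Now use \eqref{E:max}.
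\end{proof}

The lemma applies to elements of $H^1_\de(\Om)$, $\de\ge0$, extended by zero,
because functions with compact support are dense in that space.

The second inequality extends a parallel section from $\Om'$ to $\Om$. The
chaining argument is that of Jones \cite{J}. Choose balls $Q_j=B(x_j,d_j/10)$ in
$\Om$, where $d_j=d(x_j)$, with bounded overlap and such that the balls
$\frac12Q_j$ cover $\Om$. Call $i$ and $j$ neighbors if $\frac12Q_i$ meets
$\frac12Q_j$. Let $B_j=B(x_j,\Lambda d_j)$, where $\Lambda$ is a large constant
determined by lemma \ref{L:unif}. By \eqref{E:max},
\begin{equation}\label{E:sum}
 \sum_j w(x_j)^2\Bigl(d_j^2\avg_{B_j}|\phi|\Bigr)^2\le C\int w^2\phi^2dx .
\end{equation}
We consider two kinds of connection $\nabla$, with curvature $F$, over an open
set $V\subset\R^4$.
\begin{itemize}
\item[(A)] A metric connection of class $C^1$ on the trivial bundle of
quaternions. Sections are required to have unit length.
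\item[(B)] The operator $\nabla\sigma=d\sigma-b$ on real functions, where
$b\in W^{1,2}_{loc}$ and $F=db$. A change of trivialization adds a function to
$\sigma$.
\end{itemize}

\begin{prop}\label{P:hardy}
Fix $l\ge5$. Suppose that $\nabla$ has a parallel section $s$ over $V\cap\Om'$.
Let $J$ be a set of indices with $B_j\subset V$. Suppose that over each $Q_j$,
$j\in J$, there is a trivialization in which the connection form has $H^l(g)$
norm at most $m_j$. Put
\[ n_j=m_j+d_j^2\avg_{B_j}|F|_0 , \]
and let $\tilde n_j$ be the sum of the $n_i$ over the neighbors of $j$, including
$j$. In case (A), suppose that the $n_j$ are less than a certain constant
$\ep_0>0$.

Then there is a section $v$, defined on all the balls $\frac12Q_j$ whose
neighbors belong to $J$, such that in the given trivializations
\begin{equation}\label{E:v1}
 \|\nabla v\|_{H^l(\frac12Q_j)}\le C\tilde n_j .
\end{equation}
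If $s'$ is a $W^{1,1}_{loc}$ section over $V$ which equals $s$ on $V\cap\Om'$,
then
\begin{equation}\label{E:v2}
 \avg_{\frac12Q_j}|v-s'|\le C\tilde n_j+Cd_j\avg_{B_j}|\nabla s'|_0 .
\end{equation}
\end{prop}
\begin{proof}
In the radial gauge centered at $z\in B_j$, the connection form $a$ satisfies
\[ |a(x)|_0\le Cd_j\int_0^1|F((1-u)z+ux)|_0\,du . \]
Average over $x$ and $z$, noting that one of $u$ and $1-u$ is at least $\frac12$.
This gives a trivialization over $B_j$ with $d_j\avg_{B_j}|a|_0\le Cn_j$. In case
(B), use the average over $z$ of the radial primitives, which is defined for
$b\in W^{1,2}_{loc}$ by approximation.

By lemma \ref{L:unif} there is a ball $B_j'\subset\Om'\cap B(x_j,2d_j)$ whose
radius and distance from $\Sg$ are at least $cd_j$. There $|ds|_0\le|a|_0$. By
Poincar\'e's inequality, one of the values of $s$ defines a constant section
$\sigma_j$ over $B_j$ with
\[ \avg_{B_j'}|\sigma_j-s|+d_j\avg_{B_j}|\nabla\sigma_j|_0\le Cn_j . \]

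For any two sections,
$\bigl|d|\sigma-\sigma'|\bigr|\le|\nabla\sigma|+|\nabla\sigma'|$. Let $i$ be a
neighbor of $j$. Lemma \ref{L:unif} joins $B_i'$ to $B_j'$ by a chain of
boundedly many overlapping balls in $\Om'\cap B_j$, of radii comparable to $d_j$.
Poincar\'e's inequality along the chain gives $\avg_{B_i'}|\sigma_j-s|\le Cn_j$.
Hence the average of $|\sigma_i-\sigma_j|$ over $B_i'$ is at most $C(n_i+n_j)$.
By Poincar\'e's inequality again, the same holds over $B(x_j,5d_j)$. In the same
way,
\[ \avg_{B_j}|\sigma_j-s'|\le Cn_j+Cd_j\avg_{B_j}|\nabla s'|_0 . \]

Now work in the given trivialization of $Q_j$, and choose a constant section
$v_j$ with $\avg_{Q_j}|v_j-\sigma_j|\le Cn_j$. On $Q_i\cap Q_j$ the difference
$v_i-v_j$ has mean size at most $C(n_i+n_j)$. The derivative of the transition
function has $H^l$ norm at most $C(m_i+m_j)$. Therefore
$\|v_i-v_j\|_{H^{l+1}}\le C(n_i+n_j)$ there. Take a partition of unity $\chi_i$
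subordinate to the $\frac12Q_i$, with bounded derivatives, and let
$v=\sum\chi_iv_i$. In case (A), this has length close to $1$, and we divide by
its length. Both estimates follow.
\end{proof}

\chapter{Linear theory.}

This chapter treats differential forms on the compact connected space
\[ X=W\cup_f\bar\Om . \]
The first section defines the function spaces. The second shows that the wedge
pairing vanishes on exact forms and proves a de Rham theorem. The third computes
the cohomology of the anti-self-duality complex with real coefficients.

\section{Function spaces.}

Let $0\le\de\le\frac18$. On $W$ we use the Hilbert spaces of forms
\[ \cU^2_\de=H^8_\de,\qquad
 \cU^1_\de=\{\alpha\in L^2(g_0):D\alpha\in H^8_\de\},\qquad
 \cU^0_\de=\{u\in L^2(g_0):du\in\cU^1_\de\}, \]
the superscript being the degree. A $j$--form on $X$ is a pair which agrees
asymptotically through $k$:
\[ \cC^j_\de=\{(\alpha,b):\ \alpha\in\cU^j_\de,\quad
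 \beta=b-\theta k^*\alpha\in H^{6-j}_\de(\Om)\}. \]
This is a Hilbert space with coordinates $(\alpha,\beta)$. For $j=0$ we write
$(u,v)$ and $\xi=v-\theta\,u\circ k$. By \eqref{E:pull},
$\cC^2_\de=H^8_\de(W^\circ)\oplus H^4_\de(\Om)$, and
$d:\cC^j_\de\to\cC^{j+1}_\de$ is bounded. Let $\cC^+_\de$ be the self-dual part
of $\cC^2_\de$.

\begin{lemma}\label{L:mult}
Let $\de>0$.
\begin{enumerate}
\item For $\alpha,\alpha'\in\cU^1_\de$ we have $|\nabla^j\alpha|\le
Ct^\de\|\alpha\|$ for $j\le6$, and $\alpha\otimes\alpha'\in H^9_{3\de/2}$.
\item $\cC^0_\de$ is a Banach algebra, closed under composition with smooth
functions. It embeds compactly and densely in $C(X)$.
\item The products $\cC^i_\de\times\cC^j_\de\to\cC^{i+j}_\de$, $i+j\le2$, are
bounded. Multiplication by a fixed element of $\cC^1_\de$ is compact from
$\cC^0_\de$ to $\cC^1_\de$, and from $\cC^1_\de$ to $\cC^2_\de$.
\end{enumerate}
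The constants here depend on $\de$.
\end{lemma}
\begin{proof}
Let $\|\alpha\|=1$. The Sobolev embedding on unit balls gives
$|\nabla^jD\alpha|\le Ct^\de$ for $j\le5$. In particular
$|D\alpha|_0\le Ct^{\de-2}$, and integration in $t$ gives
$|\alpha|_0\le Ct^{\de-1}$. The tensor $\nabla-D$ is bounded with all its
derivatives, so the pointwise bounds follow.

Summing over the unit balls which meet $Y\times\{t\}$ gives
$\|D\alpha\|_{L^4(Y\times\{t\},\,g_0)}\le Ct^{\de-5/4}$. Integration gives
$\|\alpha\|_{L^4(Y\times\{t\},\,g_0)}\le Ct^{\de-1/4}$, so
$t^{-3\de/4}\alpha\in L^4$. This bounds $\alpha\otimes\alpha'$ in $H^0_{3\de/2}$.
In the derivatives of this product, each term either is bounded by
$|\alpha||\alpha'|$, or has one factor in $H^0_\de$ and one which is $O(t^\de)$.
This proves (1).

By (1), elements of $\cU^0_\de$ are H\"older continuous on $W$. Also
$|\xi|\le Ct^\de$, and $k$ is continuous. So $\cC^0_\de$ embeds compactly in
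$C(X)$, and it separates points. The bounds on products and compositions follow
from (1), Leibniz's rule and the fact that $k^*$ is multiplicative. For example,
\[ D(u\alpha)=uD\alpha+du\otimes\alpha,\qquad
 vb-k^*(u\alpha)=(u\circ k)\beta+\xi k^*\alpha+\xi\beta\quad\text{on }N_0 . \]
Density follows from the Stone--Weierstrass theorem.

In each of these products with a fixed $1$--form, the contribution of $\{t<s\}$
has operator norm tending to $0$ with $s$. Indeed, every term either gains weight
by (1) or contains a fixed element of some $H^l_\de$. On $\{t\ge s\}$, Rellich's
lemma applies. This proves compactness.
\end{proof}

We will also use two comparisons for $2$--tensors on $W$, where $0<\de\le\frac18$:
\begin{equation}\label{E:Lp}
 H^3_\de\subset L^p(g_0)\subset H^0_\gamma\qquad\text{for }
 p=\frac4{2-\de},\quad\gamma<\frac\de4 .
\end{equation}
The first follows by using $|\om|\le Ct^\de$ on $p-2$ of the factors in
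$\int|\om|^pt^{4-2p}d\mathrm{vol}_g$. The second is H\"older's inequality.

Fix smooth closed forms, supported off the collar, which represent a basis of
$H^2(W;\R)$. Let $\mathcal H$ be their span.

\begin{lemma}\label{L:W}
Every closed form $\om\in\cU^2_\de$ can be written $\om=d\alpha+\eta$, with
$\alpha\in\cU^1_\de$ and $\eta\in\mathcal H$. The map $\om\mapsto\alpha$ is
linear, bounded and independent of $\de$.
\end{lemma}
\begin{proof}
On $Y\times(0,\infty)$ let $P=\Delta_Y^{1/2}$, let $\iota$ be contraction with
$\partial_t$, and let $\sigma=d_Y^*P^{-1}$. We take $\sigma$ to vanish on
harmonic forms and to anticommute with $dt\we$. Then $d\sigma+\sigma d=P$ and
$d\iota+\iota d=\partial_t$. For forms supported in $\{t\le1\}$ put
\[ (R\phi)(t)=\int_0^\infty e^{-sP}\phi(t+s)\,ds,\qquad T=R(\sigma-\iota). \]
We have $(P-\partial_t)R=1$, so $dT+Td=1$.

On each eigenspace of $P$, the function $PR\phi$ is bounded pointwise by the
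maximal function of $\phi$ in $t$. Thus $R$, $PR$ and $\partial_tR$ are bounded on
$L^2(t^{-2\de}dt)$, since $\de<\frac12$. They are bounded on $L^2(t^{2\gamma}dt)$
for $\gamma\ge0$ as well, since $t\le t+s$. They commute with $P$ and
$\partial_t$. The $H^8_\de$ norm of a $2$--tensor is equivalent to
$\sum_{j\le8}\|t^{j-\de}D^j\om\|_{L^2(g_0)}$, so $T$ maps $\cU^2_\de$ to
$\cU^1_\de$.

Take a cut-off $\chi$ supported in the collar and equal to $1$ for
$t\le\frac12$. Then
\[ \om-dT(\chi\om)=(1-\chi)\om+T(d\chi\we\om) \]
is closed and of class $W^{8,2}(g_0)$ up to the boundary. Ordinary Hodge theory
on $W$ writes it as $d\alpha'+\eta$, with
$\alpha'\in W^{9,2}(g_0)\subset\cU^1_\de$.
\end{proof}

\section{The wedge pairing.}

Let $Q$ be the form $\int_W\om\we\om+\int_\Om\om'\we\om'$ on pairs of $L^2$
$2$--forms. Let $\cZ$ be the $L^2$ closure of $d\cC^1_0$. We use Stokes's theorem
in the following form: on a complete manifold, $\int dT=0$ if $T$ and $dT$ are
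integrable.

\begin{lemma}\label{L:iso}
$Q$ vanishes on $\cZ$. If $(\alpha,b)\in\cC^1_0$, and $\phi$ is a function of $t$
which vanishes for $t\ge t_0$ and is constant near $0$, then
\begin{equation}\label{E:lin}
 \int_W\phi\,d\alpha\we d\alpha+\int_\Om\phi\,db\we db
 =-\int_\Om d\phi\we\beta\we(db+k^*d\alpha).
\end{equation}
\end{lemma}
\begin{proof}
By Stokes's theorem, $Q(d\alpha,db)$ does not change when we change $\beta$, or
when we change $\alpha$ on a compact subset of $W^\circ$. So we may take $\alpha$
supported in $\{t<t_0\}$ and $b=k^*\alpha$. The two integrals then cancel, since
$k$ has degree $-1$ on $\Om$. For the same reason, the left side of \eqref{E:lin}
equals $\int_\Om\phi\,d\beta\we(db+k^*d\alpha)$, and we integrate by parts.
\end{proof}

\begin{prop}\label{P:deRham}
Let $(\om,\om')\in\cC^2_\de$ be $Q$--orthogonal to $\cZ$. Then
\[ (\om,\om')=d(\alpha,b)+(\eta,0) \]
with $(\alpha,b)\in\cC^1_\de$ and $\eta\in\mathcal H$. For every weight $w$,
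\begin{equation}\label{E:beta}
 \|\beta\|_{5,w}\le C\bigl(\|\om\|_{8,w}+\|\om'\|_{4,w}\bigr).
\end{equation}
If $(\om,\om')\in\cZ$, then $\eta=0$.
\end{prop}
\begin{proof}
Testing against forms of compact support shows that $\om$ and $\om'$ are closed.
Write $\om=d\alpha+\eta$ by lemma \ref{L:W}. If $(\om,\om')\in\cZ$, then $\om$ is
a limit of exact forms, so $\eta=0$. Let
\[ \zeta=\om'-d(\theta k^*\alpha)=\om'-\theta k^*\om-d\theta\we k^*\alpha . \]
The norm $\|\zeta\|_{4,w}$ is bounded by the right side of \eqref{E:beta}. The
pairs $(\eta,0)$ and $d(\alpha,\theta k^*\alpha)$ are orthogonal to $\cZ$, so
$(0,\zeta)$ is too.

We claim that $\zeta$, extended by zero, is closed on $\R^4$. Let $a$ be a test
$1$--form on $\R^4$. It suffices to find $(\alpha_1,b_1)\in\cC^1_0$ with
$db_1=da$ on $\Om$. With $\chi$ as above, the form $d(\chi\tilde f^*a)$ lies in
$H^8_0$, since it and its derivatives are $O(\rho^2)$ and $\rho\in L^4$. It is
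exact on $W^\circ$, so by lemma \ref{L:W} it equals $d\alpha_1$ with
$\alpha_1\in\cU^1_0$. Since $H^1(W)=0$, we have $\alpha_1=\chi\tilde f^*a+du$ for
some function $u$ on $W^\circ$. The linear homotopy from $\tilde f\circ k$ to the
identity gives
\[ a=k^*\tilde f^*a+d\psi+\beta_1\qquad\text{on }\Om\cap N, \]
where $\beta_1$ is obtained by integrating $da$ along the homotopy. By
proposition \ref{P:k}(5), $\beta_1$ and its derivatives are $O(d^2)$, so they are
square integrable. Put $b_1=a-d(\theta(\psi-u\circ k))$. Then
$b_1-k^*\alpha_1=\beta_1$ on $\Om\cap N_0$, and the claim is proved.

It follows that $\zeta=db_0$ with $b_0\in W^{1,2}_{loc}(\R^4)$. On $\Om'$ the
form $b_0$ is closed, hence exact. We can thus apply case (B) of proposition
\ref{P:hardy} to $b_0$, with $V=\R^4$ and $l=5$. By the Poincar\'e lemma on a
ball, we may take $m_j\le C\|\zeta\|_{H^4(Q_j)}$. Then $\beta=b_0-dv$ satisfies
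$d\beta=\zeta$, and \eqref{E:v1} and \eqref{E:sum} give
$\|\beta\|_{5,w}\le C\|\zeta\|_{4,w}$. Take $b=\theta k^*\alpha+\beta$.
\end{proof}

\section{The complex with real coefficients.}

\begin{thm}\label{T:exact}
There is $\de_1>0$ such that, for $0<\de\le\de_1$, the sequence
\[ 0\to\R\to\cC^0_\de\overset{d}{\longrightarrow}\cC^1_\de
 \overset{d^+}{\longrightarrow}\cC^+_\de\to0 \]
is exact.
\end{thm}
\begin{proof}
Exactness at $\cC^0_\de$ holds because $X$ is connected. Suppose that
$d^+(\alpha,b)=0$. By lemma \ref{L:iso}, $\alpha$ and $b$ are closed. Write
$\alpha=du$ and subtract $d(u,\theta\,u\circ k)$. What remains is a closed form
$\beta\in H^5_\de(\Om)$. It is a limit in $H^1_0$ of forms with compact support,
so its extension by zero is closed on $\R^4$. Thus $\beta=d\xi$ with $\xi=0$ on
$\Om'$, and $\xi\in H^6_\de$ by lemma \ref{L:hardy}.

We prove surjectivity first in $L^2$. On $\cZ$, the self-dual and anti-self-dual
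parts have equal norms, so the self-dual projection of $\cZ$ is closed. A
self-dual pair orthogonal to this projection is $Q$--orthogonal to $\cZ$. It is
closed, hence harmonic, and so it lies in $\cC^2_0$. By proposition
\ref{P:deRham}, the value of $Q$ on it is $\int_W\eta\we\eta$. This is at most
$0$, because $W$ is negative definite. So the pair is zero, and the projection is
onto.

Now let $\psi\in\cC^+_\de$, and take $(\om,\om')\in\cZ$ with self-dual part
$\psi$. For a weight $w$, let $E_w=\|\om\|^2_{0,w}+\|\om'\|^2_{0,w}$. A closed
form satisfies $d^*\om=2d^*\om^+$. Elliptic estimates on unit balls therefore
give
\[ \|\om\|^2_{8,w}+\|\om'\|^2_{4,w}\le C\bigl(E_w+\|\psi\|^2_{\cC^+_\de}\bigr) \]
whenever $|tw'|\le\de w$. In particular $(\om,\om')\in\cC^2_0$, and proposition
\ref{P:deRham} writes it as $d(\alpha,b)$.

Let $w$ be constant near $t=0$, with $|tw'|\le\de w$, so that $E_w$ is finite. We
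use $|\om|^2d\mathrm{vol}=2|\om^+|^2d\mathrm{vol}-\om\we\om$, lemma \ref{L:iso}
with $\phi=w^2-1$, and \eqref{E:beta}. Since $|d(w^2)|\le C\de w^2$, we get
\[ E_w\le C\|\psi\|^2_{\cC^+_\de}+\Bigl|\int_\Om d(w^2)\we\beta\we(\om'+k^*\om)\Bigr|
 \le C\|\psi\|^2_{\cC^+_\de}+C\de E_w . \]
The constant is independent of $\de$ and $w$, so for small $\de$ the last term
can be absorbed. Let $w$ increase to a weight comparable to $t^{-\de}$. Then
$(\om,\om')\in\cC^2_\de$, and proposition \ref{P:deRham} shows that it belongs to
$d\cC^1_\de$.
\end{proof}

\chapter{The moduli space.}

We now take $0<\de\le\de_1$ and omit it from the notation $\cC^j$. The first two
sections construct a moduli space of formal dimension one, with exactly one
reducible point. The third shows that it is compact if $\de$ is small. The fourth
derives the contradiction.

\section{Set-up.}

Let $L$ be the Hermitian line bundle on $W$ with $c_1(L)=e$. Trivialize it over
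the collar and extend it trivially to $X$. Let $E=L\oplus\C$. Its bundle of
trace-free skew-Hermitian endomorphisms is $\mathfrak g=\R\oplus L$. Choose a
connection $A_0$ which respects the splitting and is trivial over the collar and
over $\Om$. Define
\[ \cA=A_0+\cC^1(\mathfrak g),\qquad
 \cG=\{h\in\cC^0(\operatorname{End}E):h^*h=1,\ \det h=1\}. \]
An element of $\cA$ is a pair $(A,B)$ of connections over $W$ and $\Om$. Over the
collar we identify $A$ with its connection form $\alpha$, so that
$\beta=B-k^*A$ on $\Om\cap N_0$. Curvature will always mean its trace-free part.

By lemma \ref{L:mult}, $\cG$ is a Hilbert Lie group acting smoothly on $\cA$, and
$F^+:\cA\to\cC^+(\mathfrak g)$ is smooth. Let $\cM\subset\cA/\cG$ be its zero
set. We call connections with $F^+=0$ \emph{solutions}.

Write $q(F)=\tr(F\we F)=(|F^-|^2-|F^+|^2)\,d\mathrm{vol}$. On $\Om\cap N_0$,
\[ q(F_B)-k^*q(F_A)=dT,\qquad
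 T=\tr\bigl(\beta\we(F_B+k^*F_A)-\tfrac13\beta\we\beta\we\beta\bigr). \]
The form $T$ is integrable, since $\beta$ is bounded and square integrable. The
proof of lemma \ref{L:iso} therefore gives
\begin{gather}
 \int_Wq(F_A)+\int_\Om q(F_B)=\int_Wq(F_{A_0})=-2\pi^2e^2=4\pi^2,\label{E:energy}\\
 \int_W\phi\,q(F_A)+\int_\Om\phi\,q(F_B)=-\int_\Om d\phi\we T,\label{E:nonlin}
\end{gather}
for $\phi$ as in that lemma. Every solution thus has energy $4\pi^2$, which is
half the energy of an instanton on $S^4$.

Say that a sequence \emph{converges over} an open set $O\subset X$ if it
converges after multiplication by any element of $\cC^0$ with compact support in
$O$.

\begin{lemma}\label{L:proper}
Suppose that two sequences of connections converge over $O$ and are related by
gauge transformations $h_i$ which are locally of class $\cC^0$. Then a
subsequence of $h_i$ converges over $O$.
\end{lemma}
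\begin{proof}
In a local trivialization, $dh=ha-a'h$, where $a=(\alpha,b)$ and
$a'=(\alpha',b')$ are the two connection forms and $h=(u,v)$. We first bound $h$.
On $W$ we differentiate $du=u\alpha-\alpha'u$ repeatedly. Since $|u|=1$, lemma
\ref{L:mult}(1) bounds $u$ locally in $\cU^0_\de$. Near $\Sg$, the function
$\xi=v-u\circ k$ satisfies
\begin{equation}\label{E:xi}
 d\xi=\xi\,k^*\alpha-k^*\alpha'\,\xi+v\beta-\beta'v .
\end{equation}
The first two terms on the right are orthogonal to $\xi$, so
$\bigl|d|\xi|\bigr|\le C(|\beta|+|\beta'|)$. Lemma \ref{L:hardy} bounds $\xi$
locally in $H^0_\de$, and then \eqref{E:xi} bounds it in $H^6_\de$.

Let $\chi$ be a cut-off function. By the compactness statements in lemma
\ref{L:mult}, a subsequence of $\chi h_i$ converges uniformly, and
$d(\chi h_i)=h_id\chi+\chi(h_ia_i-a_i'h_i)$ converges in $\cC^1$. By theorem
\ref{T:exact}, $\chi h_i$ converges in $\cC^0$.
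\end{proof}

Thus $\cG$ acts properly and $\cA/\cG$ is Hausdorff.

\section{The index and the reducible solution.}

Let $d_0:\cC^0\to\cC^1$ and $d_1:\cC^1\to\cC^+$ be bounded, with $d_1d_0$ compact.
We call the pair Fredholm if $d_0^\dagger\oplus d_1$ is Fredholm, where
$d_0^\dagger$ is the Hilbert space adjoint. This property and the index do not
depend on the inner products, and they are stable under compact perturbations.

\begin{prop}\label{P:index}
For each connection in $\cA$, the pair $(d_A,d_A^+)$ is Fredholm of index $1$.
For $A_0$, the summand $\R$ contributes $-1$, and the summand $L$ has complex
index $1$.
\end{prop}
\begin{proof}
By lemma \ref{L:mult}(3) it suffices to treat $A_0$. Theorem \ref{T:exact}
handles the summand $\R$. For $L$ we use excision, as in \cite[section 7.1]{DK}.
Let $Z$ be the double of $W$, and extend $L$ trivially to $Z$. Let $\vartheta$ be
a function equal to $0$ on $\{t\le\frac23\}$ and to $\pi/2$ outside
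$\{t<\frac34\}$ in $W$, extended by $0$ to $X$ and to $Z$. Rotation through the
angle $\vartheta$ defines isomorphisms
\[ \cC^j_X(L)\oplus\cC^j_Z(\C)\longrightarrow\cC^j_X(\C)\oplus\cC^j_Z(L), \]
where $\cC^j_Z$ is the Sobolev space of order $10-j$. They intertwine the
differentials up to compact operators. Hence the pair is Fredholm on
$\cC_X(L)$. By the index theorem on $Z$, its complex index exceeds that on
$\cC_X(\C)$ by $-e^2=2$.
\end{proof}

In particular $d_A$ has closed range. With lemma \ref{L:proper}, the inverse
function theorem shows, as in \cite[section 4.2]{DK}, that $\cA/\cG$ is modelled
locally on $(\operatorname{im}d_A)^\perp$ modulo the stabilizer. The parallel
sections of $\R\oplus\mathfrak g$ have constant length on $X$, so they form a
subalgebra of the quaternions. The stabilizer is therefore $\{\pm1\}$, a circle
or $SU(2)$. The last case is excluded by \eqref{E:energy}. In the second case we
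call the connection \emph{reducible}.

\begin{prop}\label{P:red}
$\cM$ has exactly one reducible point, and it is represented by a connection
which preserves $L\oplus\C$.
\end{prop}
\begin{proof}
A reducible connection has a parallel section $\Phi\in\cC^0(\mathfrak g)$ with
$\Phi^2=-1$. Its eigenspaces split $E$ continuously over $X$. Since $\bar\Om$ is
acyclic, the \v Cech cohomology ring of $X$ is that of $(W,Y)$ in positive
degrees. The Chern classes $x$ and $e-x$ of the two summands satisfy
$x(e-x)=c_2(E)=0$, so $x^2+(e-x)^2=-2$. By the hypothesis on $e$, one of them is
zero.

After changing the sign of $\Phi$, there is thus a continuous unitary
automorphism $h$ of determinant one with $h\Phi=\Phi_0h$, where
$\Phi_0=\operatorname{diag}(i,-i)$. Approximate $h$ uniformly by
$h'\in\cC^0(\operatorname{End}E)$. Take the unitary part of
$\frac12(h'-\Phi_0h'\Phi)$ and divide by the square root of its determinant. By
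lemma \ref{L:mult}(2) this gives an element of $\cG$ which carries $\Phi$ to
$\Phi_0$.

The connection is now $A_0+\Phi_0a$, with $a\in\cC^1$ real. The equation $F^+=0$
prescribes $d^+a$. By theorem \ref{T:exact} it has a solution, unique up to
$d\cC^0$, and the ambiguity is removed by gauge transformations
$\exp(\Phi_0u)$.
\end{proof}

\section{Compactness.}

\subsection{Concentration of energy.}

\begin{lemma}\label{L:curv}
For every solution and every $l$, the $l$-th covariant derivative of the
curvature at a point is bounded by $C_l$ times the $L^2$ norm of the curvature on
the unit ball about that point. The constants do not depend on $\de$.
\end{lemma}
\begin{proof}
The curvature of a solution is $O(t^\de)$, so its norm attains a maximum. If
these maxima were unbounded, rescaling would give a nonflat anti-self-dual
connection on $\R^4$ with energy at most $4\pi^2$. By Uhlenbeck's theorem
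\cite{U2} it would extend over $S^4$ and have energy at least $8\pi^2$. So the
curvature is uniformly bounded. The estimates then follow from the usual interior
regularity \cite[section 2.3]{DK}.
\end{proof}

To a solution we associate the measure
\[ \mu=|F_A|^2d\mathrm{vol}+k_*\bigl(|F_B|^2d\mathrm{vol}|_{\Om\cap N_0}\bigr) \]
on $W$, of mass at most $4\pi^2$. On $N_0$, define $\hat F$ to be $F_B$ on $\Om$
and $k^*F_A$ on $\Om'$. Let $G=|\hat F|_0+|k^*F_A|_0$. For a weight $w$, put
\[ E_w=\int_Ww^2|F_A|^2+\int_\Om w^2|F_B|^2 . \]
By lemma \ref{L:curv} and proposition \ref{P:k}(1),
\begin{equation}\label{E:G}
 \int_{N_0}w^2G^2dx\le CE_w .
\end{equation}
Similarly, for each $r>0$ there is $r'>0$ such that, for all $y\in Y$,
\begin{equation}\label{E:Gloc}
 \int_{B(f(y),r')}G^2dx\le C\mu(B(y,r)).
\end{equation}

The form $\hat F$ is a limit of curvatures of connections on the Euclidean open
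set $N_0$. To see this, let $\theta_\ep$ be a cut-off function of $\varrho/\ep$
on $\Om$, equal to $0$ for $\varrho\le2\ep$ and to $1$ for $\varrho\ge3\ep$.
Extend it by zero, and put
\[ A^\ep=k_\ep^*A,\qquad B^\ep=A^\ep+\theta_\ep\beta . \]
These connections are of class $C^2$ and agree on $\Om'$. By proposition
\ref{P:k}(4), the $L^2$ norms of their curvatures over $\{\varrho<3\ep\}$ are
bounded by tails of convergent integrals. So, for a fixed solution,
\begin{equation}\label{E:approx}
 F_{A^\ep}\to k^*F_A,\qquad F_{B^\ep}\to\hat F\qquad\text{in }L^2(N_0).
\end{equation}

\begin{prop}\label{P:atoms}
For each $\ep>0$ there is $r>0$ such that $\mu(B(y,r))<\ep$ for all solutions and
all $y\in Y$.
\end{prop}
\begin{proof}
Otherwise there are solutions whose measures $\mu_i$ converge weakly to a measure
with an atom of mass $m\in(0,4\pi^2]$ at some $y\in Y$. By \eqref{E:G} we may
assume that $|\hat F_i|_0^2dx$ and $q(\hat F_i)$ converge weakly to measures $\nu$
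and $\lambda$ on $N_0$. Since $k$ has degree $+1$ on $\Om'$, we have
$k_*q(\hat F_i)=\mu_i$ over $\{t<t_0\}$. The only point of $k^{-1}(y)$ is
$z=f(y)$, so $\lambda(\{z\})=m$.

By \eqref{E:approx}, there are connections $C_i=B_i^{\ep_i}$ on $N_0$ whose
curvatures have the same limiting measures. Choose $r$ so that
$\nu(B(z,3r)\setminus\{z\})$ is as small as we please. For large $i$ there is
$r_i\in(r,2r)$ such that $C_i$ has small curvature in $L^2$ on the sphere of
radius $r_i$, rescaled to unit size. By Uhlenbeck's theorem \cite{U1}, an $SU(2)$
connection on $S^3$ with small curvature in $L^2$ is gauge equivalent to one
which is small in $W^{1,2}$. Its Chern--Simons invariant is then close to an
integer. Hence $\int_{B(z,r_i)}q(F_{C_i})$ is close to $8\pi^2\Z$. It is also
close to $m$. Therefore $m\in8\pi^2\Z$, which is impossible.
\end{proof}

\subsection{A uniform rate of decay.}

\begin{prop}\label{P:decay}
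There is $\de_0\in(0,\frac18]$, independent of $\de$, with the following
property. There are $t_1>0$ and a constant $C'$ such that every solution
satisfies
\[ \int_Wt^{-2\de_0}|F_A|^2+\int_\Om t^{-2\de_0}|F_B|^2\le C' . \]
Moreover, over $\Om\cap\{t<t_1\}$ there is a gauge transformation $v$, with
$v-1\in H^6_\de$, such that $\beta'=v\cdot B-k^*A$ satisfies
\[ \sum_{l\le6}\int_{\Om\cap\{t<t_1\}}t^{-2\de_0}|\nabla^l_{k^*A}\beta'|^2\le C'. \]
\end{prop}
\begin{proof}
Regard $SU(2)$ as the unit quaternions. We apply case (A) of proposition
\ref{P:hardy}, with $l=6$ and $V=N_0$, to
\[ \nabla\sigma=d\sigma+A^\ep\sigma-\sigma B^\ep,\qquad s=s'=1 . \]
Where $\varrho\ge3\ep$, a unit section $v$ satisfies $\nabla v=-\beta'v$.

Over $Q_j$, use a radial gauge for $B$, and the pull-back of a radial gauge for
$A$ on a ball containing $k(Q_j)$. By lemma \ref{L:curv}, $m_j$ is bounded by the
$L^2$ norms of $F_B$ and $F_A$ on balls of bounded $g$--radius about $x_j$ and
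$k(x_j)$. By \eqref{E:approx}, the numbers $n_j$ are bounded in the limit
$\ep\to0$ by
\[ n_j'=m_j+Cd_j^2\avg_{B_j}G . \]
By proposition \ref{P:atoms} and \eqref{E:Gloc}, we can choose $t_1$, the same
for all solutions, so that $B_j\subset N_0$ and $n_j'<\ep_0/2$ for all $Q_j$
within a fixed $g$--distance of $\{t<t_1\}$. Apply proposition \ref{P:hardy} to
larger and larger finite sets of these balls, with $\ep\to0$. A subsequence of
the resulting sections converges to a section $v$ which satisfies \eqref{E:v1}
and \eqref{E:v2}, with $n_j'$ in place of $n_j$ and $\nabla s'=-\beta$.

By \eqref{E:v1}, $\beta'$ is uniformly bounded. Summing \eqref{E:v1} with the
help of \eqref{E:sum} and \eqref{E:G} gives, for every weight,
\begin{equation}\label{E:bp}
 \sum_{l\le6}\int_{\Om\cap\{t<t_1\}}w^2|\nabla^l_{k^*A}\beta'|^2\le CE_w .
\end{equation}
The constant is independent of $\de$, $t_1$ and $w$. Next take $w$ comparable to
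$t^{-\de}$, for which $E_w$ is finite. The oscillation of $|v-1|$ on $\frac12Q_j$
is bounded by $C\sup_{\frac12Q_j}(|\beta|+|\beta'|)$. So \eqref{E:v2} and
\eqref{E:sum} show that $v-1\in H^0_\de$. Equation \eqref{E:xi}, with $u=1$, then
gives $v-1\in H^6_\de$.

Finally let $w$ be a weight which equals $1$ for $t\ge t_1$, is constant near
$0$, and satisfies $|tw'|\le\de_0w$. Since $q$ is gauge invariant,
\eqref{E:nonlin} holds for $\phi=w^2-1$ with $v\cdot B$ and $\beta'$ in place of
$B$ and $\beta$. The corresponding form $T$ satisfies
$|T|\le C|\beta'|(|F_B|+|k^*F_A|+|\beta'|)$. By \eqref{E:energy}, \eqref{E:G} and
\eqref{E:bp},
\[ E_w=4\pi^2-\int_\Om d(w^2)\we T\le4\pi^2+C\de_0E_w . \]
Fix $\de_0$ with $C\de_0\le\frac12$. Then $E_w\le8\pi^2$. Let $w$ increase to a
weight comparable to $t^{-\de_0}$, and use \eqref{E:bp} once more.
\end{proof}

\subsection{Convergence.}

From now on, $\de=\min(\de_1,\de_0/8)$.

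\begin{thm}\label{T:compact}
$\cM$ is compact.
\end{thm}
\begin{proof}
Take a sequence of solutions. We first show that each point of $X$ has a
neighborhood over which a subsequence converges after gauge transformations. At
points of $W^\circ$ and $\Om$ this follows from lemma \ref{L:curv}.

Let $y\in Y$, and put $p=4/(2-\de)$ and $p_0=4/(2-\de_0)$. By \eqref{E:Lp}, each
$A$ is of class $W^{1,p}(g_0)$. By proposition \ref{P:decay}, lemma \ref{L:curv}
and the proof of \eqref{E:Lp}, the curvatures $F_A$ are bounded in $L^{p_0}(g_0)$.

We use Uhlenbeck's gauge theorem at a boundary point \cite{U1},
\cite[theorem B]{W}. It provides arbitrarily small neighborhoods $O$ of $y$ in
$W$, with smooth boundary, on which a $W^{1,p}$ connection with energy below a
fixed threshold has a gauge $u\in W^{2,p}$ such that $\alpha=u\cdot A$ satisfies
\[ d^*\alpha=0,\qquad *\alpha|_{\partial O}=0,\qquad
 \|\alpha\|_{W^{1,p}}\le C\|F_A\|_{L^p}. \]
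By proposition \ref{P:atoms}, one such $O$ serves for all solutions. Since $p>2$,
the $L^p$ estimates for $d+d^*$, applied finitely many times to
$d\alpha=F-\alpha\we\alpha$, bound $\alpha$ in $W^{1,p_0}$. By \eqref{E:Lp},
$D\alpha$ is then bounded in $H^0_\gamma$, where $\gamma=\de_0/5>\de$.

On unit balls inside $O$, interior regularity for the equations $d^*\alpha=0$ and
$d^+\alpha=-(\alpha\we\alpha)^+$ bounds all the derivatives of $\alpha$.
Differentiating these equations once gives a linear elliptic system for
$D\alpha$ with bounded coefficients. Its inhomogeneous term is the product of
$\alpha$ with the curvature of $g_0$. Summing the interior estimates for that
system, we bound $D\alpha$ in $H^9_\gamma$ on a smaller neighborhood of $y$. So a
subsequence of the $\alpha$ converges there in $\cU^1_\de$. Each $u$ is locally
in $\cU^0_\de$, by the first step in the proof of lemma \ref{L:proper}.

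With $v$ from proposition \ref{P:decay}, the pair $(u,(u\circ k)v)$ is a gauge
transformation of class $\cC^0$ near $y$ in $X$. It carries the solution to
\[ \bigl(\alpha,\ k^*\alpha+(u\circ k)\beta'(u\circ k)^{-1}\bigr). \]
The derivatives of $k^*\alpha$ are bounded, so proposition \ref{P:decay} bounds
the last term in $H^6_{\de_0}$. A subsequence therefore converges in $H^5_\de$.
This proves the local statement.

The local gauges are patched as in \cite[section 4.4.2]{DK}. For two open sets,
lemma \ref{L:proper} lets us assume that the transition functions converge.
Compose both sequences of gauges with the inverses of their terms of some large
fixed index. The transition functions are then uniformly close to $1$ on a given
compact part of the overlap, and we can cut off their logarithms by lemma
\ref{L:mult}(2). Induction over a finite cover of $X$ completes the proof.
\end{proof}

\section{Proof of the theorem.}

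We regard $F^+$ as a section over $\cA/\cG$, and perturb it by terms of finite
rank, as in \cite{DS}. In each slice it is a Fredholm map. It is therefore proper
on a small closed ball, and it stays so under perturbations which are small in
$C^1$. By theorem \ref{T:compact}, the interiors of finitely many such balls
cover $\cM$. Small perturbations supported in their union leave the zero set
compact. We choose the balls so that only one, centered at the reducible
solution, contains reducible connections.

In the slice at the reducible solution, the derivative of $F^+$ splits into a
real part and a complex part. The real part is an isomorphism by theorem
\ref{T:exact}. The complex part has complex index $1$ by proposition
\ref{P:index}. Add a small complex linear map of finite rank, multiplied by an
invariant bump function, so that the complex part becomes surjective. This term
vanishes on the reducible connections, so the origin is still the only reducible
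zero. Near the origin, the zero set in the slice is now a $2$--disk on which the
stabilizer acts by rotation. Its quotient is a half-open interval whose endpoint
is the reducible solution.

The zeros which are not regular form a compact set of irreducible connections.
Choose finitely many sections, supported away from the reducible solution, which
span the cokernels over that set. By Sard's theorem, adding a generic small
combination of them makes every irreducible zero regular.

By propositions \ref{P:index} and \ref{P:red}, the perturbed zero set is a
compact $1$--manifold with exactly one boundary point. There is no such manifold.
Hence the embedding $f$ does not exist. \qed

\chapter*{Remaining questions.}

The class of square $-2$ keeps the energy below that of an instanton, so that no
bubbling has to be described. We expect the theorem to hold whenever the
intersection form of $W$ is definite and not diagonalizable, but we have not
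proved this. One would need to compactify moduli spaces in which instantons
concentrate on $\Sg$, and proposition \ref{P:atoms} is only a first step.

Quasisymmetry enters through lemma \ref{L:unif} and proposition \ref{P:k}, both
of which require uniform control at all scales. The argument says nothing about
embeddings which are merely H\"older continuous with H\"older continuous inverse.

\backmatter

\end{document}
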